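\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ord}{\operatorname{ord}}
\begin{document}

\title{The First Wall for K-moduli of Hypersurfaces in Projective Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Ascher, DeVleming and Liu proved that, for a hypersurface $X\subset\PP^n$ of degree $d$ and a sufficiently small $c>0$, the pair $(\PP^n,cX)$ is K-semistable if and only if $X$ is GIT semistable [ADL1]. This had been conjectured by Gallardo, Martinez-Garcia and Spotti [GMS]. The value of $c$ at which the two notions part is called the \emph{first wall}. It was computed for plane curves in [ADL1], and for quartic surfaces in [ADL2]. In arbitrary dimension, the best lower bound we know of comes from local volumes ([Liu], [BJ]) and the recent proof of the ordinary double point gap conjecture [OAI]. For large $n$ that bound is about $0.307/d$.

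In this paper we compute the first wall in every dimension $n\ge 3$, for all even $d$ and all odd $d\ge 9$ ($d\ge 13$ if $n=3$). For even $d$ it equals $(n+1)/(nd)$. The main step is a sharp gap theorem: a klt degeneration of $\PP^n$, other than $\PP^n$ itself, has stability threshold at most $1-1/n$. We obtain it by studying the tangent hyperplanes to the image of the limit of $|\cO_{\PP^n}(1)|$.

\section{Degenerations of Projective Space}

We work over $\C$, and assume throughout that $n\ge 2$. See [KM] for the terminology on singularities.

\paragraph{Definition} A klt Fano variety $Y$ is a \emph{degeneration of $\PP^n$} if it is the fiber over $0$ of a flat projective morphism $\cY\to T$ with the following properties: $(T,0)$ is a smooth pointed curve, $\cY$ is normal, $-K_{\cY/T}$ is $\Q$-Cartier and relatively ample, and all other fibers are isomorphic to $\PP^n$.
\bigskip

The next lemma is standard.

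\paragraph{Lemma 2.1}{\it Let $Y$ be a degeneration of $\PP^n$. There is an ample $\Q$-Cartier Weil divisor $H$ on $Y$ such that
$$
-K_Y\sim (n+1)H \qquad\text{and}\qquad h^0(Y,mH)=\binom{m+n}{n}\ \ \text{for all } m\ge 0.
$$
Every limit on $Y$ of hypersurfaces of degree $d$ belongs to $|dH|$.}
\bigskip

\noindent Proof. Localize $T$ at $0$. By Tsen's theorem the generic fiber is a projective space. Let $\cH$ be the closure of a hyperplane, and let $H$ be its restriction to $Y$. Since $Y$ is irreducible and principal, $\cH$ generates the class group of $\cY$. This gives $-K_{\cY/T}\sim(n+1)\cH$ and the last assertion.

By inversion of adjunction $\cY$ is klt, so $\cO_{\cY}(m\cH)$ is Cohen-Macaulay ([KM], 5.25). Thus this sheaf is flat over $T$ and restricts to $\cO_Y(mH)$. The latter has no higher cohomology, by Kawamata-Viehweg vanishing, and the Euler characteristic is constant in the family. $\Box$
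\bigskip

We write $R=\bigoplus_m R_m$, where $R_m=H^0(Y,mH)$, and fix a basis $x_0,\dots,x_n$ of $R_1$. It defines a rational map $\varphi:Y\dashrightarrow\PP^n$. Let $Z$ be the closure of the image, and set $k=\dim Z$. By construction $Z$ lies in no hyperplane.

\paragraph{Lemma 2.2}{\it If $Y\not\cong\PP^n$, then $1\le k\le n-1$.}
\bigskip

\noindent Proof. Since $Z$ spans $\PP^n$, it is not a point. If $k=n$, the $x_i$ are algebraically independent. Then the subring $\C[x_0,\dots,x_n]$ has the same Hilbert function as $R$, and so equals $R$. $\Box$

\paragraph{Definition} We call $Y$ a \emph{quadric cone} if
$$
R=\C[x_0,\dots,x_n,u]/(Q),
$$
where $\deg u=2$ and $Q$ is an irreducible quadratic form in $x_0,\dots,x_n$. In this case $Z=(Q=0)\subset\PP^n$. These varieties occur as the fibers over $\tau=0$ of the families $(Q=\tau u)\subset\PP(1^{n+1},2)\times\mathbb{A}^1$.

\section{Tangent Hyperplanes and the Stability Threshold}

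We first recall the invariants that govern K-stability. Let $v$ be a divisorial valuation on $Y$, with log discrepancy $A(v)$. For $s\in R_m$, let $v(s)$ be the value of $v$ on the $\Q$-Cartier divisor $(s=0)$. Set
$$
S(v)=\lim_{m}\ \frac{n+1}{m\dim R_m}\ \max_{\{s_i\}}\ \sum_i v(s_i),
$$
where $m$ is sufficiently divisible and $\{s_i\}$ runs over the bases of $R_m$. This is the expected vanishing order of $-K_Y$ along $v$.

\paragraph{Definition} Let $X\in|dH|$, and let $c\ge0$ be a rational number such that $(Y,cX)$ is klt and
$$
\theta(c):=1-\frac{cd}{n+1}>0.
$$
The \emph{stability thresholds} of $Y$ and of $(Y,cX)$ are
$$
\delta(Y)=\inf_v\frac{A(v)}{S(v)},\qquad
\delta(Y,cX)=\inf_v\frac{A(v)-c\,v(X)}{\theta(c)\,S(v)}.
$$
In particular $\delta(Y,cX)\le\delta(Y)/\theta(c)$.
\bigskip

We need the following facts about log Fano pairs.

\paragraph{Theorem 3.1}{\it

\noindent (1) {\rm ([Fu], [Li], [BJ])} A log Fano pair is K-semistable if and only if $\delta\ge1$.

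\noindent (2) {\rm ([LXZ], 1.2; [BLZ])} A log Fano pair with $\delta<1$ has a special test configuration with negative Futaki invariant whose central fiber has the same stability threshold.

\noindent (3) {\rm ([LWX])} Every special test configuration of a K-semistable log Fano pair with Futaki invariant zero has K-semistable central fiber. For one such test configuration the central fiber is K-polystable.} $\Box$
\bigskip

To bound $\delta$ from above we must bound $S$ from below. We do this in two kinds of local ring $\cO$. The first is the local ring of $Y$ at a smooth point, not necessarily closed, at which $x_0\ne0$. We map $R$ to it by setting $x_0=1$. The second is the local ring at the origin of the orbifold chart $(Q=0)\subset\mathbb{A}^{n+1}$ of a quadric cone. We map $R$ to it by setting $u=1$. In both cases $\cO$ is Cohen-Macaulay, and each $R_m$ embeds in $\cO$.

The filtration in the next proof goes back to Corvaja and Zannier [CZ]. Closely related estimates appear in [Au] and [HL]. What matters for us is that the hypothesis is local, because $|H|$ may have a large base locus.

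\paragraph{Estimate 3.2}{\it Let $v$ be centered at the maximal ideal of $\cO$. If $f_i\in R_{e_i}$, $1\le i\le l$, form a regular sequence in this maximal ideal, then
$$
S(v)\ \ge\ \sum_{i=1}^l\frac{v(f_i)}{e_i}.
$$}

\noindent Proof. Order $\N^l$ by the weight $\sum\alpha_iv(f_i)$, breaking ties lexicographically. Define ideals of $\cO$ by
$$
I_\alpha=(f^\beta:\beta\ge\alpha),\qquad I_\alpha^+=(f^\beta:\beta>\alpha).
$$
On $I_\alpha$ the valuation $v$ is at least the weight of $\alpha$. In particular $\bigcap I_\alpha=0$.

Since the sequence is regular, $\cO$ is flat over $\C[f_1,\dots,f_l]$. Hence multiplication by $f^\alpha$ identifies $\cO/(f_1,\dots,f_l)$ with $I_\alpha/I_\alpha^+$. Put
$$
G_m^\alpha=(R_m\cap I_\alpha)/(R_m\cap I_\alpha^+),
$$
so that $\sum_\alpha\dim G_m^\alpha=\dim R_m$. Multiplication by $f_i^j$ embeds $G_{m-je_i}^\alpha$ in $G_m^{\alpha+j\epsilon_i}$, where $\epsilon_i$ is the $i$th unit vector. Therefore
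$$
\sum_\alpha\alpha_i\dim G_m^\alpha
=\sum_{j\ge1}\ \sum_{\alpha_i\ge j}\dim G_m^\alpha
\ \ge\ \sum_{j\ge1}\dim R_{m-je_i}
=(1+o(1))\,\frac{m\dim R_m}{(n+1)e_i}.
$$
Now lift bases of the $G_m^\alpha$ to a basis of $R_m$, and use it in the definition of $S(v)$. $\Box$

\subsection{The First Gap}

Assume that $Y\not\cong\PP^n$. Choose a smooth dense open set $Y^0\subset Y$ on which $x_0\ne0$ and $\varphi$ is a smooth morphism onto a smooth open set $Z^0\subset Z$. Let $\Lambda\subset Z$ be a subvariety meeting $Z^0$, and let $F$ be a component of its preimage in $Y^0$. Then $F$ has the same codimension as $\Lambda$, and $\ord_F$ restricts to $\ord_\Lambda$.

Let $\rho$ be the rank of the Hessian of a general linear form tangent to $Z$ at a general point.

\paragraph{Theorem 3.3}{\it Let $Y\not\cong\PP^n$ be a degeneration of $\PP^n$. Then
$$
\delta(Y)\ \le\ \frac{\rho}{\rho+1}\ \le\ 1-\frac1n.
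$$}

\noindent Proof. By Lemma 2.2, $Z$ has tangent hyperplanes. Let $f_1$ be a general linear form tangent to $Z$ at a general point $z\in Z^0$. By biduality, its contact locus is a linear space $\Lambda\ni z$ of codimension $\rho$ in $Z$ ([GKZ], Chapter 1). Since $f_1$ does not vanish identically on $Z$, we have $\rho\ge1$.

Let $f_2,\dots,f_\rho$ be general linear forms vanishing on $\Lambda$. Then $\Lambda$ is an irreducible component of $Z\cap(f_1=\dots=f_\rho=0)$, so the $f_i$ form a regular sequence in $\cO_{Y,F}$. We have $A(\ord_F)=\rho$ and $\ord_F(f_1)\ge2$. Estimate 3.2 gives $S(\ord_F)\ge\rho+1$. Finally $\rho\le k\le n-1$. $\Box$

\subsection{The Second Gap}

For hypersurfaces of odd degree we need to go a little below $1-1/n$. Set
$$
\gamma_3=\frac58,\qquad \gamma_n=\frac{2n-2}{2n+1}\quad\text{for } n\ge4.
$$

\paragraph{Theorem 3.4}{\it Let $n\ge3$, and let $Y\not\cong\PP^n$ be a degeneration of $\PP^n$ with $\delta(Y)>\gamma_n$. Then $Y$ is a quadric cone.}
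\bigskip

In the proof we add to the tangent hyperplane a quadric of multiplicity 3, as in Pukhlikov's method of hypertangent divisors [Pu]. When this fails, $Z$ contains many lines, and we conclude by classical projective differential geometry (compare [GH]).
\bigskip

\noindent Proof. By Theorem 3.3, $\rho\ge3$ if $n\ge4$, and $\rho=k=2$ if $n=3$.

Choose a general point of $Y^0$, with image $z$. Let $t=(t_1,\dots,t_k)$ be affine linear functions on $(x_0\ne0)$ that are local coordinates on $Z$ at $z$. They identify a small analytic neighborhood $U$ of $z$ with a ball in $\C^k$. Near the chosen point, $\varphi$ is the projection of a product onto $U$.

Let $R'_m\subset R_m$ be the space of sections that are algebraic over $\C(x_0,\dots,x_n)$. For $g\in R'_m$ the function $g/x_0^m$ is locally constant on the fibers of $\varphi$. We regard it as a holomorphic function on $U$, and still denote it by $g$. Notice that $R'_2$ contains $R_1$, the products of two elements of $R_1$, and in particular all polynomials of degree $\le2$ in $t$.

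Fix $y\in R_1$ whose Hessian with respect to $t$ has rank $\rho$ on $U$. For $p\in U$, let $f_p\in R_1$ be $y$ minus its Taylor polynomial of degree 1 at $p$. Let $q_p$ be the quadratic form that is the leading term of $f_p$.
\medskip

\noindent{\it Claim. If $h\in R'_2$ has multiplicity $\ge3$ at $p$, then $h$ vanishes on the germ $(f_p=0)$.}
\medskip

Suppose not, and let $F$ be the corresponding component of the fiber over $p$.

If $n\ge4$, then $q_p$ is irreducible, and so is the germ $(f_p=0)$. Hence $f_p$, $h$ and $k-2$ general linear forms through $p$ have an isolated common zero at $p$. Estimate 3.2 for $\ord_F$ gives
$$
\delta(Y)\ \le\ \frac{k}{2+\frac32+(k-2)}\ \le\ \frac{n-1}{n+\frac12}\ =\ \gamma_n.
$$

If $n=3$, then $(f_p=0)$ is a node, and $h$ is not identically zero on one of its branches. Make an affine change of $t$ so that $p=0$ and this branch is tangent to $(t_2=0)$. For general $\lambda$, the function $h+\lambda t_2^2$ is not identically zero on either branch. Let $v$ be the monomial valuation on $\cO_{Y,F}$ with $v(t_1)=2$ and $v(t_2)=3$. Then $A(v)=5$, $v(f_p)\ge5$ and $v(h+\lambda t_2^2)\ge6$. Estimate 3.2 gives $\delta(Y)\le5/8$.

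Both cases contradict the hypothesis, and the claim is proved.
\medskip

By the claim, every $g\in R'_2$ agrees on $(f_p=0)$ with its Taylor polynomial of degree 2 at $p$. Taking $g=f_p$, we see that $(f_p=0)$ is contained in the cone $(q_p(t-p)=0)$. The two germs have the same number of components, so they are equal. We conclude:
\begin{quote}
$(*)$ For every $p\in U$ and every $w$ with $q_p(w)=0$, each $g\in R'_2$ restricts to a polynomial of degree $\le2$ on the line $s\mapsto p+sw$.
\end{quote}

\noindent{\it $Z$ is a quadric.} Let $g\in R_1$. Applying $(*)$ to $g$ and to $g^2$, we find that $g$ has degree $\le1$ on these lines. So they are lines of $\PP^n$ contained in $Z$. Moreover the Hessian of $g$ at $p$ is a multiple of $q_p$.

Write $g_{ij}=\lambda y_{ij}$, where $\lambda$ is holomorphic on $U$ and subscripts denote derivatives. Differentiating once more gives $\lambda_ly_{ij}=\lambda_jy_{il}$, that is, $d\lambda\wedge dy_i=0$ for all $i$. Since $\rho\ge2$, the function $\lambda$ is constant, and $g-\lambda y$ is affine in $t$. Thus $1,t_1,\dots,t_k,y$ span $R_1$, and $Z$ is a hypersurface.

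The section of $Z$ by a general 3-plane meeting $U$ is an irreducible surface in $\PP^3$ with two distinct lines through its general point. Such a surface is a plane or a quadric. As $Z$ is not a hyperplane, $Z=(Q=0)$ is a quadric.
\medskip

\noindent{\it $Y$ is a quadric cone.} Let $B=\C[x_0,\dots,x_n]/(Q)\subset R$. By Lemma 2.1, $R_2=B_2\oplus\C u$ for some $u$. If $u$ is transcendental over $B$, then $B[u]$ has the same Hilbert function as $R$, and we are done.

Suppose instead that $u\in R'_2$. We may choose the $x_i$ so that $Z\cap(x_0\ne0)$ is the graph $y=q(t)$ of a quadratic form $q$, with $z$ at the origin, and repeat the argument for $(*)$ in these coordinates. Then $q_p=q$ for all $p$. Let $u=\sum u_j$ be the Taylor expansion of $u$ into forms of degree $j$ in $t$.

If $q(w)=0$, then $(*)$ gives $\partial_w^3u=0$, and hence $\partial_w^3u_j=0$ for every $j$. It follows that
$$
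u_j(w+\epsilon t)=\epsilon^j\,u_j(t+w/\epsilon)=O(\epsilon^{j-2}).
$$
Since $q$ has no repeated factor, $q^{j-2}$ divides $u_j$ for $j\ge3$. So $u_j=0$ for $j\ge5$, $u_4$ is a multiple of $y^2$, and $u_3$ is $y$ times a linear form in $t$. This means that $u\in B_2$, a contradiction. $\Box$

\subsection{The Quadric Cones}

On a quadric cone every divisor of odd degree passes through the vertex. This gives two more inequalities.

\paragraph{Lemma 3.5}{\it Let $Y$ be a quadric cone, and let $X\in|dH|$ with $d$ odd. Then
$$
\theta(c)\,\delta(Y,cX)\ \le\ \min\left\{\frac{n-1-c}{n},\ \frac{n+1-3c}{n+2}\right\}.
$$}

\noindent Proof. The chart $(Q=0)\subset\mathbb{A}^{n+1}$ is \'etale over $Y$ away from the origin, so we can compute log discrepancies on it ([KM], 5.20). There the equation of $X$ is $aL+(\text{terms of degree}\ge3)$, where $a\in\C$ and $L$ is a nonzero linear form.

Blow up the origin, with exceptional divisor $E\cong Z$, and set $v_0=\ord_E$. Then $A(v_0)=n-1$ and $v_0(X)\ge1$. Estimate 3.2, applied to $n$ general linear forms, gives $S(v_0)\ge n$.

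Next let $\Gamma$ be a component of $Z\cap(L=0)$. The quadric $Z$ is normal, hence smooth at the generic point of $\Gamma$. Let $v_1$ be the monomial valuation with weight 1 along $E$ and weight 2 along the strict transform of the cone over $\Gamma$. Then $A(v_1)=n+1$, $v_1(L)\ge3$ and $v_1(X)\ge3$. Estimate 3.2, applied to $L$ and $n-1$ general linear forms, gives $S(v_1)\ge n+2$. $\Box$

\section{The First Wall}

For $n\ge2$ and $d\ge2$ define
$$
c_1=c_1(n,d)=
\begin{cases}
\dfrac{n+1}{nd} & \text{if $d$ is even,}\\[3mm]
\dfrac{n+1}{nd-(n+1)} & \text{if $d$ is odd and $d\ge n+1$,}\\[3mm]
\dfrac{n+1}{(n+2)d-3(n+1)} & \text{if $d$ is odd and $d\le n+1$.}
\end{cases}
$$
For odd $d$, this is the larger of the last two expressions.

\paragraph{Theorem 4.1}{\it Assume that one of the following holds:

(a) $d$ is even;

(b) $d$ is odd, $n\ge4$ and $(9-d)(n+1)\le4d$ (for instance, $d\ge9$);

(c) $d$ is odd, $n=3$ and $d\ge13$.

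\noindent Let $c>0$ be a rational number. Then:

\noindent (1) If $c<c_1$ and $(Y,cX)$ is K-semistable, where $Y$ is a degeneration of $\PP^n$ and $X\in|dH|$, then $Y\cong\PP^n$.

\noindent (2) If $c<c_1$ and $X\subset\PP^n$ has degree $d$, then $(\PP^n,cX)$ is K-semistable (resp.\ K-polystable, resp.\ K-stable) if and only if $X$ is GIT semistable (resp.\ polystable, resp.\ stable).

\noindent (3) There is a GIT semistable hypersurface $X\subset\PP^n$ of degree $d$ such that $(\PP^n,cX)$ is not K-semistable for any $c>c_1$.}

\paragraph{Remarks}

\noindent (i) The formula agrees with the known values: $3/(2d)$ and $3/(2d-3)$ for plane curves of even and odd degree $d\ge4$ [ADL1], and $1/3$ for quartic surfaces [ADL2]. The first two examples in the proof of (3) are the direct analogues of those in [ADL1].

\noindent (ii) The local volume method gives $\delta(Y)\le2^{1/n}(1-1/n)$ in place of Theorem 3.3. This is the origin of the constant $1-\log2\approx0.307$ in the introduction.

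\noindent (iii) We do not determine the first wall for the remaining odd degrees with $n\ge3$. These are $d\le11$ for $n=3$, $d=3$, $d=5$ for $n\ge5$, and $d=7$ for $n\ge14$. In those cases our proof still gives (3), and it gives (1) and (2) for $c<(n+1)/(nd)$.
\bigskip

\noindent Proof. (1) We show more precisely that there is a continuous function $\eta<1$ on $[0,c_1)$ such that
\begin{equation}\label{eta}
\delta(Y,cX)\le\eta(c)\qquad\text{whenever } Y\not\cong\PP^n \text{ and } (Y,cX) \text{ is klt}.
\end{equation}

If $d$ is even, take $\eta(c)=(1-1/n)/\theta(c)$ and use Theorem 3.3.

If $d$ is odd, Theorem 3.4 and Lemma 3.5 allow us to take
$$
\eta(c)=\frac1{\theta(c)}\max\left\{\gamma_n,\ \min\left\{\frac{n-1-c}{n},\ \frac{n+1-3c}{n+2}\right\}\right\}.
$$
The inner minimum is less than $\theta(c)$ exactly when $c<c_1$. It remains to check that $\gamma_n\le\theta(c_1)$. For $n=3$ and $d\ge4$ this reads $d\ge12$. For $n\ge4$ and $d\ge n+1$ it reads $3(n+1)\le(n-1)d$, which always holds. For $n\ge4$ and $d\le n+1$ it reads $(9-d)(n+1)\le4d$.
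\medskip

\noindent (2) Let $v$ be the valuation of a one-parameter subgroup, with weights $w_0,\dots,w_n$ normalized by $\min w_i=0$. Then $A(v)=S(v)=\sum w_i$. So the Futaki invariant of the induced test configuration of $(\PP^n,cX)$ is a positive multiple of
$$
A(v)-c\,v(X)-\theta(c)S(v)=c\left(\frac{d}{n+1}\sum w_i-v(X)\right),
$$
that is, of the Hilbert-Mumford weight. Hence K-semistability and K-polystability imply their GIT counterparts, as is well known. Notice also that a special test configuration of $\PP^n$ with central fiber $\PP^n$ is an equivariant $\PP^n$-bundle over $\mathbb{A}^1$. It is therefore induced by a one-parameter subgroup.

Now let $X$ be GIT semistable. Consider the set of real $c\in[0,c_1]$ such that
\begin{equation}\label{ss}
A(v)-c\,v(X)\ge\theta(c)S(v)\qquad\text{for all } v.
\end{equation}
It contains $0$, because $\PP^n$ is K-semistable, so it is an interval $[0,c^*]$. Suppose that $c^*<c_1$. Estimate 3.2, with $l=1$, gives $v(X)\le d\,S(v)$. Thus for $c>c^*$,
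$$
A(v)-c\,v(X)\ \ge\ \bigl(\theta(c^*)-(c-c^*)d\bigr)\,S(v).
$$
It follows that, for rational $c$ slightly larger than $c^*$, the pair $(\PP^n,cX)$ is klt and
$$
\eta(c)<\delta(\PP^n,cX)<1.
$$
By (\ref{eta}), the test configuration given by Theorem 3.1(2) has central fiber $\PP^n$. So it comes from a one-parameter subgroup with negative Hilbert-Mumford weight, a contradiction. Hence $c^*=c_1$, and $(\PP^n,cX)$ is K-semistable for all $c\le c_1$.

Assume moreover that $X$ is GIT polystable, and let $c<c_1$. By Theorem 3.1(3) and part (1), a one-parameter subgroup of weight zero degenerates $(\PP^n,cX)$ to a K-polystable pair $(\PP^n,cX_0)$. As $X$ is polystable, $X_0$ is projectively equivalent to $X$. Finally, in both theories, stable means polystable with finite automorphism group.
\medskip

\noindent (3) Give the elements of a basis of linear forms weights with sum zero. For a form $P$, let $w(P)$ be the least weight of a monomial of $P$. Then $w$ is additive on products, and $P$ is GIT semistable if and only if $w(P)\le0$ for every such $w$.

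We use the following observation, which is proved by expanding the determinant. If $q$ is a nondegenerate quadratic form in $r$ variables whose weights have sum $\sigma$, then $w(q)\le2\sigma/r$.

Set $q=x_1^2+\dots+x_n^2$, $Q=x_0^2+q$ and $j=\lfloor d/2\rfloor$. In each case we may assume that $\theta(c)>0$.
\medskip

\noindent{\it Case 1: $d$ even.} Take $X=(Q^j=0)$, which is GIT semistable. For $v=\ord_Q$ we have $A(v)=1$ and $S(v)=1/2$. So (\ref{ss}) requires $1-cj\ge\theta(c)/2$, that is, $c\le c_1$.
\medskip

\noindent{\it Case 2: $d$ odd and $d\ge n+1$.} Take $X=(Q^jx_0=0)$. The weights induced on the linear forms modulo $x_0$ have sum $-w(x_0)$, and $Q$ is nondegenerate modulo $x_0$. Hence $w(Q)\le-2w(x_0)/n$. Since also $w(Q)\le0$ and $j\ge n/2$, we get
$$
w(Q^jx_0)\le(j-n/2)\,w(Q)\le0.
$$
So $X$ is GIT semistable. For $v=\ord_Q$, condition (\ref{ss}) again requires $1-cj\ge\theta(c)/2$, which now reads $c\le c_1$ with $d=2j+1$.
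\medskip

\noindent{\it Case 3: $d$ odd and $d\le n+1$.} Let $G$ be a general singular cubic. It has a node, so we can write
$$
G=x_0q+C(x_1,\dots,x_n).
$$
The form $G$ is GIT semistable. Indeed, otherwise every invariant of positive degree would be divisible by the discriminant. The discriminant would then generate the ring of invariants, which is impossible because smooth cubics have moduli. Take $X=(q^{j-1}G=0)$.

Given $w$, choose a basis $y_0,\dots,y_n$ of linear forms adapted to $w$, such that $y_1,\dots,y_n$ span the same space as $x_1,\dots,x_n$. Put $a=w(y_0)$. Then $w(q)\le-2a/n$. Since $\partial G/\partial y_0$ is a nonzero multiple of $q$,
$$
w(G)\le a+w(q)\le(1-n/2)\,w(q).
$$
If $w(q)\ge0$, this gives $w(q^{j-1}G)\le(j-n/2)\,w(q)\le0$. If $w(q)<0$, then $w(q^{j-1}G)\le w(G)\le0$. So $X$ is GIT semistable.

Blow up the point $(1:0:\dots:0)$, and then the intersection of the exceptional divisor with the strict transform of $(q=0)$. Let $v$ be the valuation of the last exceptional divisor. Then $A(v)=n+1$, $v(q)=3$ and $v(x_i)=1$ for $i\ge1$, and so $v(X)\ge3j$. Estimate 3.2, applied to $q,x_2,\dots,x_n$, gives $S(v)\ge n+\frac12$. Thus (\ref{ss}) requires
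$$
n+1-3jc\ \ge\ \theta(c)\left(n+\tfrac12\right),
$$
that is, $c\le c_1$. $\Box$
\bigskip

We finish with the case of equality in Theorem 3.3.

\paragraph{Corollary 4.2}{\it Let $n\ge3$. A degeneration $Y$ of $\PP^n$ has $\delta(Y)=1-1/n$ if and only if it is a quadric cone with $Q$ nondegenerate. If $d$ is even, $Y\not\cong\PP^n$ and $(Y,c_1X)$ is K-polystable, then $Y$ is this cone, and $X=(u^{d/2}=0)$ up to automorphisms.}
\bigskip

\noindent Proof. Suppose that $\delta(Y)=1-1/n$. Since $\gamma_n<1-1/n$, Theorem 3.4 shows that $Y$ is a quadric cone. Theorem 3.3 gives $\rho=n-1$, so $Q$ is nondegenerate.

Conversely, let $Q$ be nondegenerate and let $d=2j$. We saw above that $(\PP^n,c_1(Q^j=0))$ is K-semistable, and that $\ord_Q$ gives equality in (\ref{ss}). The test configuration of $\ord_Q$ is $(Q=\tau u)$. By Theorem 3.1(3), its central fiber $(Y,c_1(u^j=0))$ is K-semistable. Hence $\delta(Y)\ge\theta(c_1)=1-1/n$, and equality holds by Theorem 3.3.

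For the last assertion, K-semistability gives $\delta(Y)\ge1-1/n$, so $Y$ is this cone. The valuation $v_0$ in the proof of Lemma 3.5 has $A(v_0)=n-1$ and $S(v_0)\ge n$. Therefore $v_0(X)=0$, and the test configuration of $v_0$ has Futaki invariant zero. Its central fiber is $(Y,c_1(u^j=0))$, which is isomorphic to $(Y,c_1X)$ by K-polystability. $\Box$

\end{document}
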